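\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}^Z}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CP}{\mathbb{CP}^\infty}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Sect}{Sect}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
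\DeclareMathOperator*{\colim}{colim}

\title{Stable classes of surface bundles, the mod $p$ Johnson filtration and Serre's goodness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

In his course on Galois cohomology \cite{serre}, J.-P. Serre asked when the cohomology of a group can be read from its finite quotients. He called a group $\Gamma$ \textit{good} if, for every finite $\Gamma$-module $A$, the comparison map
$$H^n(\widehat{\Gamma};A)\longrightarrow H^n(\Gamma;A)$$
from the cohomology of the profinite completion is bijective for all $n$. Equivalently, every class of positive degree with finite coefficients vanishes on some subgroup of finite index. Free groups, surface groups and braid groups are good.

In 1978, P. Deligne \cite{deligne} found a basic obstruction for the symplectic group. It follows from his theorem that, for $g\geq 2$ and $p$ odd, the first Chern class of the Hodge bundle stays nonzero modulo $p$ on every finite index subgroup of $Sp_{2g}(\Z)$. So goodness fails for this group, and it already fails for a stable class with trivial coefficients.

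The mapping class group $\M_g$ of a closed oriented surface $\Sigma$ of genus $g$ surjects onto $Sp_{2g}(\Z)$. Whether it is good is a long-standing problem in Grothendieck--Teichm\"uller theory (see \cite{LS}). It amounts to asking whether the moduli stack of curves is aspherical in the \'etale sense. The answer is positive for $g\leq 2$ and, as far as we know, open for $g\geq 3$. In view of Deligne's theorem, the first question to decide is the following one:

\medskip
\textit{Can a stable class of $\M_g$ with finite coefficients survive on every subgroup of finite index?}
\medskip

By the theorem of I. Madsen and M. Weiss \cite{MW}, the stable classes are those pulled back along the Madsen--Tillmann map
$$\alpha_g: B\M_g\longrightarrow \Omega^\infty MTSO(2).$$
Rationally they are the polynomials in the Miller--Morita--Mumford classes $e_i$. Modulo $p$ there are many more, as S. Galatius showed \cite{gal1}.

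Some cases of the question were known. L. Funar and W. Pitsch \cite{FP} used quantum representations to prove that the universal central extension of $\M_g$ is residually finite, which covers degree two. R. Charney and F. Cohen \cite{CC} obtained a family of torsion classes, related to the image of $J$, from finite symplectic groups. S. Morita \cite{mor} wrote a cocycle for $e_1$ in terms of the Johnson homomorphism. With N. Kawazumi \cite{KM} he did the same for every $e_i$ with rational coefficients. Clearing denominators, this treats a given $e_i$ at almost all primes, but it gives nothing about the remaining primes or about torsion classes.

Our starting point is the disproof of Perron's conjecture by R. Riba \cite{riba}. He identifies the class of the $2$-cocycle of the Casson invariant modulo $p$ with a multiple of $e_1$, and shows that it is nonzero on the mod $p$ Torelli group. The identification writes $e_1$ modulo $p$ using only two ingredients:
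\begin{itemize}
\item the action of mapping classes on a finite $p$-quotient of $\pi_1\Sigma$, through the first Zassenhaus mod $p$ Johnson homomorphism,
\item Poincar\'e duality on $\Sigma$, through the intersection form.
\end{itemize}
A cocycle built in this way is defined on a finite group, so it dies one step further down the mod $p$ Johnson filtration. In this paper we show that \textit{every} stable class can be built from these two ingredients, provided that one uses all the Zassenhaus quotients and takes Poincar\'e duality with coefficients in a spectrum. Denoting by $\I_g(k)$ the terms of the mod $p$ Johnson filtration, which have finite index in $\M_g$, we get the following result:

\begin{theorem}\label{A}
Let $g\geq 2$, let $p$ be a prime and let $A$ be a finite abelian $p$-group. For every $x\in H^n(\Omega^\infty MTSO(2);A)$ there is an integer $k$ such that $\alpha_g^*(x)$ lies in the image of the inflation map
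$$H^n(\M_g/\I_g(k);A)\longrightarrow H^n(\M_g;A).$$
In particular, if $n\geq 1$ then $\alpha_g^*(x)$ vanishes on $\I_g(k)$.
\end{theorem}

There is no restriction on the prime or on the degree. Applying the theorem to the reduction of an integral class modulo each prime power dividing $N$, we obtain:

\begin{corollary}
Let $g\geq 2$, $n\geq 1$ and $N\geq 1$. For every $x\in H^n(\Omega^\infty MTSO(2);\Z)$, the class $\alpha_g^*(x)$ is divisible by $N$ on a finite index subgroup of $\M_g$. This applies to all the classes $e_i$.
\end{corollary}

Thus the question above has a negative answer. The same holds with coefficients in the tensor powers of $H_p=H^1(\Sigma;\Fp)$, for the mapping class group $\M_g^1$ of a surface with a marked point.

\begin{theorem}\label{B}
Let $g\geq 2$. The following comparison maps are surjective:
\begin{enumerate}
\item[(i)] $H^n(\widehat{\M}_g;A)\to H^n(\M_g;A)$, for every finite abelian group $A$ with trivial action and $3n\leq 2g-2$,
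\item[(ii)] $H^n(\widehat{\M}{}^1_g;H_p^{\otimes r})\to H^n(\M^1_g;H_p^{\otimes r})$, for every prime $p$ and $3(n+r)\leq 2g-2$.
\end{enumerate}
\end{theorem}

The method also applies to automorphism groups of free groups.

\begin{theorem}\label{C}
Let $F_r$ be the free group of rank $r\geq 2n+2$ and let $A$ be a finite abelian $p$-group. Every class in $H^n(\Aut(F_r);A)$ is inflated from the image of $\Aut(F_r)$ in the automorphism group of a finite characteristic $p$-quotient of $F_r$.
\end{theorem}

These results do not prove that $\M_g$ is good. They settle the surjectivity of the comparison map in the stable range, for the coefficients listed above. We say nothing about injectivity or about arbitrary finite modules, and the integer $k$ of Theorem \ref{A} is not explicit.

\subsection*{Structure of the paper}

In \textbf{Section \ref{s1}} we collect the results that we quote.

In \textbf{Section \ref{s2}} we study local systems of spectra on towers of spaces, and we construct their direct images.

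In \textbf{Section \ref{s3}} we complete at $p$ the universal surface bundle, together with its space of pairs of distinct points and its unit tangent bundle.

In \textbf{Section \ref{s4}} we prove Poincar\'e duality for the completed bundle, and we deduce Theorem \ref{A} and Theorem \ref{B}(i).

In \textbf{Section \ref{s5}} we prove Theorem \ref{B}(ii), and in \textbf{Section \ref{s6}} we prove Theorem \ref{C}.

\section{Preliminaries}\label{s1}

Throughout the paper $p$ is a fixed prime and $\Sigma$ has genus $g\geq 2$. We work with the $\infty$-categories of spaces and of spectra. A space is of \textit{finite type} if it has a CW model with finitely many cells in each dimension.

\subsection{Pro-$p$ completions and the mod $p$ Johnson filtration}

We denote by $G^{(p)}$ the pro-$p$ completion of a group $G$.

\begin{defi}
A group $G$ is \textit{$p$-good} if $H^*(G^{(p)};M)\to H^*(G;M)$ is bijective for every finite $p$-primary continuous $G^{(p)}$-module $M$.
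\end{defi}

It is classical that finitely generated free groups, including $\Z$, and fundamental groups of closed oriented surfaces of positive genus are $p$-good (cf. \cite[I.2.6 and I.4]{serre}).

Set $\pi=\pi_1\Sigma$, with lower central series $\pi_i$ and Zassenhaus series $\pi^Z_k=\prod_{ip^j\geq k}(\pi_i)^{p^j}$. Following \cite{cooper} and \cite{riba}, the \textit{mod $p$ Johnson filtration} is
$$\I_g(k)=\ker\big(\M_g\to \Out(\pi/\pi^Z_{k+1})\big).$$
The groups $\pi^Z_k$ are characteristic and form a basis of the pro-$p$ topology of $\pi$. Hence the closure of $\M_g$ in $\Out(\pi^{(p)})$ is $\varprojlim_k \M_g/\I_g(k)$.

Let $P$ be the fundamental group of the space of ordered pairs of distinct points of $\Sigma$. Forgetting the second point gives a surjection $P\to\pi$. Its kernel $\pi'$ is the fundamental group of the once-punctured surface, which is free of rank $2g$.

\begin{prop}[{\cite[Propositions 1.4 and 2.2]{MT}}]\label{conf}
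The sequence $1\to \pi'^{(p)}\to P^{(p)}\to \pi^{(p)}\to 1$ is exact, and its three groups have trivial centre.
\end{prop}

The next statement is the special case that we need of the injectivity theorem of Y. Hoshi and S. Mochizuki. It only serves to identify our finite quotients with the groups $\M_g/\I_g(k)$.

\begin{teo}[{\cite[Theorem B]{HM}}]\label{HM}
The closure of $\M_g$ in $\Out(P^{(p)})$ maps isomorphically onto the closure of $\M_g$ in $\Out(\pi^{(p)})$.
\end{teo}

\subsection{The Madsen--Tillmann map}

Let $L$ be the universal oriented plane bundle over $\CP$. The spectrum $MT=MTSO(2)$ is the Thom spectrum of $-L$. It is bounded below and its homotopy groups are finitely generated.

Let $q:E\to B=B\M_g$ be the universal surface bundle and $T$ its vertical tangent bundle. The map $\alpha_g$ of \cite{MaTi} is the adjoint of
$$\Sigma^\infty B_+\longrightarrow E^{-T}\longrightarrow MT,$$
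where the first arrow is the Pontryagin--Thom map and the second one classifies $T$.

\begin{teo}[\cite{harer}, \cite{MW}, with the ranges of \cite{boldsen}, \cite{RW}]\label{MW}
For $3n\leq 2g-2$, the following maps induce isomorphisms on integral homology in degree $n$:
\begin{enumerate}
\item[(i)] the map $\alpha_g$, from $B\M_g$ to the component of $\Omega^\infty MT$ in which it lands,
\item[(ii)] the map $\M_{g,k}\to\M_g$ which caps the $k$ boundary components of a surface with discs.
\end{enumerate}
\end{teo}

\subsection{Fibrewise Poincar\'e duality}

A \textit{local system} on a space $X$ is a functor from $X$ to spectra. We write $\Sect(X;V)$ for its spectrum of sections. For a map $f$, the pull-back $f^*$ has a left adjoint $f_!$ (fibrewise homology) and a right adjoint $f_*$ (fibrewise sections). We use the same letter for a spectrum $F$ and for the constant local system with value $F$.

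Denote by $F^T$ the local system on $E$ with fibre $F\wedge S^{T_x}$ at $x$, and define $F^L$ on $\CP$ in the same way. A map $t:MT\to F$ is the same thing as a section of $F^L$. It pulls back to a section $t_E$ of $F^T$.

For $x\in\Sigma$ there is a collapse map $\Sigma_+\to \Sigma/(\Sigma-x)\simeq S^{T_x}$, where the quotient is a homotopy cofibre. These maps give a morphism $\theta:q^*q_!F\to F^T$. The following is the fibrewise form of Atiyah duality (see \cite[Chapters 18 and 19]{MS} and \cite{CK}).

\begin{teo}\label{atiyah}
The adjoint $D:q_!F\to q_*F^T$ of $\theta$ is an equivalence. If $\varepsilon:q_!F\to F$ is the counit, then $\varepsilon D^{-1}$ is induced by the Pontryagin--Thom map. Consequently, for $t:MT\to F$, the map $\Omega^\infty t\circ\alpha_g:B\to\Omega^\infty F$ is the section $\varepsilon D^{-1}(t_E)$ of the constant system $F$.
\end{teo}

\section{Local systems on towers of spaces}\label{s2}

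In this section we set up a language in which one can say that a local system, or a morphism between local systems, comes from a finite quotient. It is the analogue for spectra of the theory of finite modules over a profinite group, in the spirit of \cite{AM}. We first give the definitions, then construct direct images, and end with two approximation statements.

\subsection{Definitions}

Let $\F$ be the stable $\infty$-category of spectra with finitely many nonzero homotopy groups, all of them finite $p$-groups. Brown--Comenetz duality \cite{BC} is an equivalence $I:\F^{op}\to\F$ with $I^2\simeq id$ and $\pi_nIF=Hom(\pi_{-n}F,\mathbb{Q}/\Z)$.

\begin{defi}
A \textit{tower} is a sequence $X=(\cdots\to X_2\to X_1)$ of pointed connected spaces of finite type, regarded as a pro-space. We set
$$\Loc(X)=\colim_i \Fun(X_i,\F).$$
A \textit{module} on $X$ is a finite $p$-primary $\pi_1X_i$-module $M$, for some $i$, and we write $H^*(X;M)=\colim_i H^*(X_i;M)$.
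\end{defi}

We pass to cofinal subsequences without mention. The towers that we need are the following:
\begin{itemize}
\item the constant tower of a space $X$, for which $\Loc(X)=\Fun(X,\F)$,
\item the tower $BG=(B(G/N_i))_i$ of a profinite group $G$ with a countable basis $\{N_i\}$ of open normal subgroups, whose cohomology is the continuous cohomology of $G$,
\item the tower $K=(K(\Z/p^m,2))_m$.
\end{itemize}

By definition, every object and every morphism of $\Loc(X)$ is defined over some $X_i$. The $\infty$-category $\Loc(X)$ is stable. Pointwise truncation gives it a bounded $t$-structure, whose heart consists of the modules on $X$. A morphism is an equivalence if and only if it is one on the fibre at the base point. In particular, \textit{pull-back along any map of towers is exact and reflects equivalences.}

\begin{lema}\label{ff}
Let $h:X'\to X$ be a map of towers which induces isomorphisms $H^*(X;M)\to H^*(X';M)$ for all modules $M$ on $X$. Then $h^*:\Loc(X)\to\Loc(X')$ is fully faithful.
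\end{lema}

\begin{proof}
For $V,W\in\Loc(X)$, the fibrewise mapping spectrum $\map(V,W)$ is bounded above and its homotopy groups are finite $p$-groups. The spectrum of morphisms from $V$ to $W$ is $\colim_i\Sect(X_i;\map(V,W))$. It is computed by a spectral sequence with $E_2^{s,t}=H^s(X;\pi_t\map(V,W))$, which has finitely many terms in each total degree. The map $h^*$ is an isomorphism on $E_2$.
\end{proof}

\subsection{Direct images}

\begin{defi}
A map of towers $f:X\to Y$ is \textit{small} if its homotopy fibres $Z_i$ form a tower $Z$, and $\bigoplus_s H^s(Z;M)$ is finite for every module $M$ on $Z$.
\end{defi}

\begin{prop}\label{push}
If $f:X\to Y$ is small, then $f^*:\Loc(Y)\to\Loc(X)$ has a right adjoint $f_*$ and a left adjoint $f_!=If_*I$. The fibre of $f_*V$ is $\colim_i\Sect(Z_i;V)$.
\end{prop}

\begin{proof}
We may assume that $V$ is defined over $X_1$ and has no homotopy above degree $b$. Let $W_i$ be the direct image of $V$ along $X_i\to Y_i$, formed among all local systems of spectra. Its fibre is $\Sect(Z_i;V)$, which has no homotopy above degree $b$ and has finite $p$-primary homotopy groups. So for every integer $a$, the truncations $\tau_{\geq a}W_i$ belong to $\Loc(Y)$. They form an ind-object $W^{(a)}$. If $V'\in\Loc(Y)$ has no homotopy below degree $a$, then
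\begin{equation}\label{rep}
\Map(f^*V',V)\simeq\colim_i\Map_{Y_i}(V',\tau_{\geq a}W_i)\simeq \Map_{\Ind\Loc(Y)}(V',W^{(a)}).
\end{equation}

We show that $W^{(a)}$ lies in $\Loc(Y)$. The $t$-structure extends to $\Ind\Loc(Y)$, compatibly with filtered colimits \cite[Lemma C.2.4.3]{SAG}. The homotopy objects of $W^{(a)}$ are the ind-modules $(\pi_nW_i)_i$ for $a\leq n\leq b$. There is a spectral sequence
\begin{equation}\label{ss}
H^s(Z;\pi_tV)\Longrightarrow \colim_i\pi_{t-s}\Sect(Z_i;V).
\end{equation}
Since $f$ is small, its abutment is finite in each degree and vanishes below some degree $a_0$.

A sequence of modules $M_i$ with finite colimit is isomorphic, as an ind-object, to a single module. Indeed, for $i$ large $M_i$ surjects onto the colimit, and the kernel of this surjection is killed in some $M_j$. Then the image of $M_i$ in $M_j$ is the required module.

Hence all homotopy objects of $W^{(a)}$ lie in $\Loc(Y)$. Since $W^{(a)}$ is a finite iterated extension of their shifts, it lies in $\Loc(Y)$ too. For $a\leq a_0$ it does not depend on $a$. By \eqref{rep} it is the value $f_*V$ of a right adjoint, and it has the stated fibre.

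Finally, $I$ is an anti-equivalence of $\Loc(X)$ and of $\Loc(Y)$ which commutes with $f^*$. Therefore $If_*I$ is a left adjoint.
\end{proof}

For a map of spaces whose fibre is a connected finite complex, these are the usual functors $f_*$ and $f_!$.

\begin{lema}[Base change]\label{bc}
Consider a commutative square of towers
$$\xymatrix{X'\ar[r]^{h}\ar[d]_{f'} & X\ar[d]^{f}\\ Y'\ar[r]^{l} & Y}$$
with $f$ and $f'$ small. Suppose that the map of fibres $Z'\to Z$ induces isomorphisms on cohomology for all modules on $Z$. Then the canonical morphisms $l^*f_*\to f'_*h^*$ and $f'_!h^*\to l^*f_!$ are equivalences.
\end{lema}

\begin{proof}
On the fibre at the base point, the first morphism is $\colim_i\Sect(Z_i;V)\to\colim_i\Sect(Z'_i;V)$. This is an equivalence by \eqref{ss}. The second morphism is obtained from the first by applying $I$.
\end{proof}

As usual, the base change morphisms are compatible with units, with counits and with pasting of squares.

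We will also use the following functoriality. For $F\in\F$, the object $f_!F$ corepresents $V\mapsto\Map_{\Loc(X)}(F,f^*V)$. By the Yoneda lemma, $f_!F$ is then a covariant functor of $X$, among towers with a small map to $Y$. The maps between these towers need not be small. Dually, $f_*F$ is a contravariant functor of $X$. Both structures are compatible with base change.

\subsection{Approximation}

Let $W$ be a bounded below spectrum with finitely generated homotopy groups. Set $W_m=\tau_{\leq m}(W/p^m)$. These spectra belong to $\F$ and form an inverse system under $W$. We denote by $\Sph$ the sphere spectrum.

\begin{lema}\label{approx}
\begin{enumerate}
\item[(i)] Let $X$ be a space of finite type and $V\in\Fun(X,\F)$. Every section $\Sph\to V$ factors through a morphism $\Sph_m\to V$, for some $m$.
\item[(ii)] Let $A$ be a finite abelian $p$-group. Every class in the cohomology with coefficients in $A$ of a component of $\Omega^\infty W$ is pulled back from $\Omega^\infty W_m$, for some $m$.
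\end{enumerate}
\end{lema}

\begin{proof}
(i) Let $F\in\F$. The fibres of the maps $\Sph\to\Sph/p^m$ are copies of $\Sph$, with transition maps given by $p$. Since $F[1/p]=0$, we get $\colim_m\map(\Sph/p^m,F)\simeq F$. Replacing $\Sph/p^m$ by $\Sph_m$ only changes homotopy groups in degrees which tend to $-\infty$. So $\colim_m\map(\Sph_m,F)\simeq F$. These spectra are uniformly bounded above and $X$ is of finite type, so the colimit commutes with taking sections over $X$.

(ii) By translation we may take the component of $0$. The groups $\pi_kW$ are finitely generated, so the towers $(\pi_kW_m)_m$ and $(\pi_kW/p^m)_m$ are pro-isomorphic. For a finitely generated abelian group $G$ and $k\geq 1$, one has
$$\colim_mH^*(K(G/p^m,k);A)\cong H^*(K(G,k);A),$$
see \cite{AM} and \cite[\S 3]{sullivan}. Induction over the Postnikov towers, using the Serre spectral sequence, gives $\colim_mH^*(\Omega_0^\infty W_m;A)\cong H^*(\Omega_0^\infty W;A)$.
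\end{proof}

\section{The completion of the universal surface bundle}\label{s3}

The duality of Theorem \ref{atiyah} is built from the complement of the diagonal. The aim of this section is to show that the spaces involved all have profinite models in which the fibres are completed at $p$.

Consider the following spaces over $E$:
\begin{itemize}
\item $E^2=E\times_BE$, with projections $q_1,q_2$ and diagonal $d:E\to E^2$,
\item $C=E^2-d(E)$, with the first projection $j:C\to E$,
\item the unit circle bundle $u:U\to E$ of $T$.
\end{itemize}
A tubular neighbourhood of the diagonal gives a square of spaces over $E$, where $E^2$ maps to $E$ by $q_1$:
\begin{equation}\label{square}
\vcenter{\xymatrix{U\ar[r]\ar[d]_{u} & C\ar[d]\\ E\ar[r]^{d} & E^2 .}}
\end{equation}
It is a homotopy push-out over each $x\in E$, since it describes $\Sigma$ as the union of $\Sigma-x$ and a disc. The induced equivalence between the vertical cofibres is the identification $S^{T_x}\simeq\Sigma/(\Sigma-x)$ used to define $\theta$.

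The spaces $B,E,E^2,C,U$ are aspherical and of finite type. We choose a base point in $U$, which gives base points in all of them, and we write $\Gamma_X=\pi_1X$. Then \eqref{square} is the square of classifying spaces of a commutative square of groups. We have $\Gamma_B=\M_g$, $\Gamma_E=\M_g^1$ and $\Gamma_{E^2}=\Gamma_E\times_{\Gamma_B}\Gamma_E$. The kernel of $\Gamma_C\to\Gamma_B$ is $P$. The kernel of $\Gamma_U\to\Gamma_E$ is central and infinite cyclic. It is generated by the loop $\zeta\in\pi'$ in which the second point turns around the first.

\begin{prop}\label{compl}
For $X=B,E,E^2,C,U$ there are profinite groups $G_X$ with countable bases, and homomorphisms $\Gamma_X\to G_X$ with dense image, with the following properties.
\begin{enumerate}
\item[(i)] The homomorphisms induced by $q$, $q_1$, $q_2$, $j$ and the arrows of \eqref{square} extend to these groups, and $G_{E^2}=G_E\times_{G_B}G_E$.
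\item[(ii)] The extensions of $q,q_1,j,u$ are surjective, with respective kernels $\pi^{(p)}$, $\pi^{(p)}$, $\pi'^{(p)}$ and $\Z_p$. The last kernel is central and topologically generated by $\zeta$.
\item[(iii)] $G_B=\varprojlim_k\M_g/\I_g(k)$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $P$ is finitely generated, $\Aut(P^{(p)})$ is a profinite group with a countable basis. Let $G_C$ be the closure of the image of $\Gamma_C$ in it. By Proposition \ref{conf}, $G_C$ contains $P^{(p)}$ as the group of inner automorphisms.

Let $N_1=\pi'^{(p)}$ and $N_2$ be the kernels of the two projections $P^{(p)}\to\pi^{(p)}$. They are closed and normalized by $\Gamma_C$, hence normal in $G_C$. Define
$$G_B=G_C/P^{(p)},\qquad G_E=G_C/N_1,\qquad G_{E^2}=G_C/(N_1\cap N_2).$$
The group $G_B$ is the closure of $\M_g$ in $\Out(P^{(p)})$, so (iii) is Theorem \ref{HM}.

Both $G_C/N_1$ and $G_C/N_2$ are extensions of $G_B$ by $\pi^{(p)}$. Their outer actions agree on the dense image of $\M_g$, so they are equal. As $\pi^{(p)}$ has trivial centre, both extensions are canonically identified with $\Aut(\pi^{(p)})\times_{\Out(\pi^{(p)})}G_B$. This gives a homomorphism $G_{E^2}\to G_E\times_{G_B}G_E$. It is an isomorphism, because it is a map of extensions of $G_B$ by $\pi^{(p)}\times\pi^{(p)}$ which is the identity on the kernel and on the quotient. The diagonal of the fibre product extends $d$.

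Let $G_U$ be the closure of the image of $\Gamma_U$ in $G_C$. The element $\zeta$ is central in $G_U$. The map $G_U\to G_E$ has compact and dense image, so it is surjective. Its kernel $G_U\cap\pi'^{(p)}$ contains $\zeta^{\Z_p}$ and is contained in the centralizer of $\zeta$ in $\pi'^{(p)}$.

We compute this centralizer. It is a closed subgroup of a free pro-$p$ group, so it is free. It has nontrivial centre, so it is isomorphic to $\Z_p$. Let $\eta$ be a generator and write $\zeta=\eta^a$ with $a\in\Z_p$. In a suitable basis of $\pi'$ we have $\zeta^{\pm1}=\prod_i[a_i,b_i]$. The abelianization $\Z_p^{2g}$ is torsion free, so $\eta$ lies in the closed commutator subgroup. The image of $\zeta$ in the second lower central quotient $\bigwedge^2\Z_p^{2g}$ is $\pm\sum_i a_i\wedge b_i$, which is not divisible by $p$. Hence $a$ is a unit, and the kernel of $G_U\to G_E$ is $\zeta^{\Z_p}$.

The completed square commutes because it does so on the dense image of $\Gamma_U$.
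\end{proof}

We write $\check X=BG_X$, and we denote the maps between these towers by the same letters as before. Pull-back along $X\to\check X$ will be called \textit{restriction}.

The fibres of $q,q_1,j,u$ are the towers of $\pi^{(p)},\pi^{(p)},\pi'^{(p)}$ and $\Z_p$. The groups $\pi,\pi',\Z$ are $p$-good and have finite classifying spaces. So Lemma \ref{bc} gives the following result:

\begin{lema}\label{restr}
The maps of towers $q:\check E\to\check B$, $q_1:\check E^2\to \check E$, $j:\check C\to\check E$ and $u:\check U\to\check E$ are small, and their two direct images commute with restriction. Moreover $q^*q_!\simeq q_{1!}q_2^*$ on $\Loc(\check E)$.
\end{lema}

\section{From duality to finite quotients}\label{s4}

By Theorem \ref{atiyah}, the map $\Omega^\infty t\circ\alpha_g$ is built from the section $t_E$, the equivalence $D$ and the counit $\varepsilon$. In this section we construct each of them over the completed bundle. We fix $F\in\F$ and a map $t:MT\to F$.

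\subsection{The section}

Define an object of $\Loc(\check E)$ by
$$\check F^T=\cofib(u_!F\to F).$$
By Lemma \ref{restr}, its restriction to $E$ is $F^T$.

\begin{lema}\label{section}
There are an integer $m$ and a morphism $\check t:\Sph_m\to\check F^T$ in $\Loc(\check E)$ whose restriction to $E$, precomposed with $\Sph\to\Sph_m$, is $t_E$.
\end{lema}

\begin{proof}
A central extension $A\to G'\to G$ gives a fibre sequence $BG'\to BG\to K(A,2)$, functorially in the extension. We apply this to $\Z\to\Gamma_U\to\Gamma_E$, and to the finite quotients of $\Z_p\to G_U\to G_E$. We get a commutative square of towers
$$\xymatrix{E\ar[r]\ar[d] & \CP\ar[d]\\ \check E\ar[r] & K .}$$
The top arrow classifies $T$, for a suitable choice of the generator of $\Z$. The square is covered by a commutative square formed by $U$, $\check U$ and the base points $v:*\to\CP$ and $v:*\to K$. The fibres of the four covering maps are $S^1$ or $B\Z_p$, so Lemma \ref{bc} applies to all four sides.

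Set $\check F^L=\cofib(v_!F\to F)\in\Loc(K)$. It pulls back to $F^L$ on $\CP$ and to $\check F^T$ on $\check E$, compatibly over $E$.

By Lemma \ref{approx}(i), the section $t$ of $F^L$ factors through a morphism $\Sph_m\to F^L$ over $\CP$. The map $\CP\to K$ induces isomorphisms on cohomology with finite $p$-primary coefficients. By Lemma \ref{ff}, this morphism is then the pull-back of a morphism $\Sph_m\to\check F^L$ in $\Loc(K)$. We take $\check t$ to be the pull-back of the latter to $\check E$.
\end{proof}

\subsection{The duality}

\begin{prop}\label{dual}
There is a morphism $\check\theta:q^*q_!F\to\check F^T$ in $\Loc(\check E)$ which restricts to $\theta$. Its adjoint $\check D:q_!F\to q_*\check F^T$ is an equivalence in $\Loc(\check B)$ and restricts to $D$.
\end{prop}

\begin{proof}
The completion of \eqref{square} is a commutative square of towers, each with a small map to $\check E$. By the functoriality explained after Lemma \ref{bc}, it gives a commutative square in $\Loc(\check E)$:
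$$\xymatrix{u_!F\ar[r]\ar[d] & j_!F\ar[d]\\ F\ar[r] & q_{1!}F .}$$
By Lemma \ref{restr}, its restriction to $E$ is the fibrewise homology of \eqref{square} with coefficients in $F$. That is a push-out. Restriction is exact and reflects equivalences, so the square above is a push-out too. Therefore $\check F^T\simeq\cofib(j_!F\to q_{1!}F)$.

We define $\check\theta$ as the composition
$$q^*q_!F\simeq q_{1!}F\longrightarrow\cofib(j_!F\to q_{1!}F)\simeq\check F^T.$$
Its restriction is the fibrewise collapse map $\theta$. Since $q_!$ and $q_*$ commute with restriction, $\check D$ restricts to $D$. By Theorem \ref{atiyah}, $D$ is an equivalence, and hence so is $\check D$.
\end{proof}

\subsection{The factorization}

Putting the two constructions together, we get a statement about the map $\alpha_g$ itself.

\begin{teo}\label{factor}
For every $F\in\F$ and every $t:MT\to F$, there is an integer $k$ such that $\Omega^\infty t\circ\alpha_g$ factors up to homotopy as
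$$B\M_g\longrightarrow B(\M_g/\I_g(k))\longrightarrow\Omega^\infty F.$$
\end{teo}

\begin{proof}
Consider the following composition in $\Loc(\check B)$, whose first arrow is the adjoint of the morphism $\check t$ of Lemma \ref{section}:
$$\Sph_m\longrightarrow q_*\check F^T\xrightarrow{\ \check D^{-1}\ }q_!F\xrightarrow{\ \varepsilon\ }F.$$
It is a morphism between two constant systems. By the definition of $\Loc(\check B)$ and Proposition \ref{compl}(iii), it is defined over $B(\M_g/\I_g(k))$ for some $k$. Precomposing with $\Sph\to\Sph_m$, we get a section of the constant system $F$, that is, a map $B(\M_g/\I_g(k))\to\Omega^\infty F$.

By Lemma \ref{section} and Proposition \ref{dual}, the pull-back of this section to $B\M_g$ is $\varepsilon D^{-1}(t_E)$. By Theorem \ref{atiyah}, this is $\Omega^\infty t\circ\alpha_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{approx}(ii), the restriction of $x$ to the component containing the image of $\alpha_g$ is pulled back from $\Omega^\infty MT_m$, for some $m$. Apply Theorem \ref{factor} to the canonical map $t:MT\to MT_m$.
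\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(i)]
We may assume that $A$ is a $p$-group. By Theorem \ref{MW}(i) and the universal coefficient theorem, every class in $H^n(\M_g;A)$ with $3n\leq 2g-2$ is of the form $\alpha_g^*(x)$. By Theorem \ref{A}, it is inflated from a finite quotient.
\end{proof}

\section{Twisted coefficients}\label{s5}

In this section we prove Theorem \ref{B}(ii). We follow the method of E. Looijenga \cite{loo}, which finds the twisted cohomology inside the ordinary cohomology of the fibre powers of $E$. All cohomology without specified coefficients is taken with coefficients in $\Fp$.

Let $E^l$ be the $l$-fold fibre power of $E$ over $B$, and let $G_{E^l}$ be the $l$-fold fibre power of $G_E$ over $G_B$. We call a class of $H^*(E^l)$ \textit{continuous} if it comes from $H^*(G_{E^l})$. The continuous classes form a subring. Denote by $\Delta_{ij}\in H^2(E^l)$ the class of the diagonal $x_i=x_j$, and by $\psi_i$ the Euler class of $T$ on the $i$-th factor.

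\begin{lema}\label{diag}
The classes $\Delta_{ij}$ and $\psi_i$ are continuous.
\end{lema}

\begin{proof}
Let $F$ be the Eilenberg--MacLane spectrum of $\Fp$. The system $\check F^L$ has a single homotopy group, namely $\Fp$ in degree $2$, and the spaces of the tower $K$ are simply connected. So $\check F^L$ is constant, and hence $\check F^T\simeq F[2]$.

The morphism $\check\theta:q_{1!}F\to F[2]$ is then adjoint to a morphism $F\to F[2]$ over $\check E^2$. Precomposing with the unit $\Sph\to F$ gives a class in $H^2(G_{E^2})$. Its restriction to $E^2$ is the Thom class of the diagonal, that is, $\Delta_{12}$. Its further pull-back along $d$ is the Euler class of $T$. The general case follows by pulling back along projections.
\end{proof}

\begin{lema}\label{powers}
If $3m\leq 2g-2$, then every class in $H^m(E^l)$ is continuous.
\end{lema}

\begin{proof}
Let $C_k\subset E^k$ be the space of $k$-tuples of distinct points in a fibre. The homotopy fibre of the map $C_k\to(\CP)^k$ classifying the $k$ tangent planes is $B\M_{g,k}$. We compare $C_k$ with $B\times(\CP)^k$ as spaces over $(\CP)^k$, using Theorem \ref{MW}(ii). This shows that, in degrees at most $m$, the ring $H^*(C_k)$ is generated by $H^*(B)$ and the classes $\psi_i$, as observed in \cite{BT}.

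Stratify $E^l$ according to which coordinates coincide. Each stratum $S$ is a copy of some $C_k$. Its closure $\overline S$ is a multi-diagonal, and the class $[\overline S]$ is a product of classes $\Delta_{ij}$. By the previous paragraph, Theorem \ref{A} and Lemma \ref{diag}, every class of degree at most $m$ on $S$ is the restriction of a continuous class on $E^l$.

Let $X_c$ be the open union of the strata of codimension less than $2c$, so that $X_0=\emptyset$ and $X_l=E^l$. Suppose that $y\in H^m(E^l)$ vanishes on $X_c$. By the fibrewise Gysin sequence, its restriction to $X_{c+1}$ is a sum of Gysin images of classes $y_S\in H^{m-2c}(S)$, where $S$ runs over the strata of codimension $2c$. Extend each $y_S$ to a continuous class $z_S$ on $E^l$. Then $y-\sum_Sz_S[\overline S]$ vanishes on $X_{c+1}$, and it differs from $y$ by a continuous class. The result follows by induction on $c$.
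\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(ii)]
We work in the derived category of discrete $\Fp[G_E]$-modules. Let $R$ be the derived direct image of $\Fp$ along $q_1:G_{E^2}\to G_E$. Since $\pi$ is $p$-good, $R$ has cohomology $\Fp$, $H_p$, $\Fp$ in degrees $0,1,2$, and it restricts to the corresponding complex for $\Gamma_E$.

The diagonal section splits off the cohomology in degree $0$. The continuous class $\Delta_{12}$ gives a morphism $\Fp[-2]\to R$ which is an isomorphism on $H^2$, and this splits off the cohomology in degree $2$. Hence
$$R\simeq\Fp\oplus H_p[-1]\oplus\Fp[-2].$$
By the K\"unneth formula, $H^*(G_{E^{r+1}})=H^*(G_E;R^{\otimes r})$, and the same holds for the discrete groups. Therefore the map
$$H^n(G_E;H_p^{\otimes r})\longrightarrow H^n(\M_g^1;H_p^{\otimes r})$$
is a direct summand of the map $H^{n+r}(G_{E^{r+1}})\to H^{n+r}(E^{r+1})$. By Lemma \ref{powers}, the latter is surjective for $3(n+r)\leq 2g-2$. Since $G_E$ is a quotient of $\widehat{\M}{}_g^1$, the theorem follows.
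\end{proof}

\section{Automorphisms of free groups}\label{s6}

A graph does not satisfy Poincar\'e duality, but its suspension spectrum is dualizable, and so it has an Euler characteristic in families. In this last section we show that this Euler characteristic factors through finite quotients and detects all the stable cohomology of $\Aut(F_r)$.

We change notation. Let $B=B\Aut(F_r)$, and let $q:E\to B$ be the universal fibration with fibre a wedge $X$ of $r$ circles. Let $G$ be the closure of $\Aut(F_r)$ in $\Aut(F_r^{(p)})$. Denote by $\check B$, $\check E$, $\check E^2$ the towers of the groups
$$G,\qquad F_r^{(p)}\rtimes G,\qquad (F_r^{(p)}\times F_r^{(p)})\rtimes G.$$
As $F_r$ is $p$-good, the maps $q,q_1,q_2$ are small, their direct images commute with restriction, and $q^*q_!\simeq q_{1!}q_2^*$.

The fibrewise trace of the identity of $\Sigma^\infty X_+$ is an endomorphism of the constant system $\Sph$ on $B$, that is, a map $\chi:B\to\Omega^\infty\Sph$.

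\begin{lema}\label{trace}
For every $m$, the composition of $\chi$ with $\Omega^\infty\Sph\to\Omega^\infty\Sph_m$ factors through the classifying space of a finite quotient of $G$.
\end{lema}

\begin{proof}
Set $F=\Sph_m$. By functoriality, the diagonal gives morphisms $F\to q_{1!}F$ and $q_{2*}F\to F$ in $\Loc(\check E)$. By adjunction we get the two outer arrows of the following diagram in $\Loc(\check B)$:
$$F\longrightarrow q_*q_{1!}F\longleftarrow q_!q_{2*}F\longrightarrow F.$$
The middle arrow is the adjoint of $q^*q_!q_{2*}F\simeq q_{1!}q_2^*q_{2*}F\to q_{1!}F$.

The restriction of this diagram to $B$ is given fibrewise by
$$F\longrightarrow\map(X_+,F\wedge X_+)\longleftarrow X_+\wedge\map(X_+,F)\longrightarrow F.$$
Here the first arrow is induced by the identity of $X$, the second is the canonical map, and the third is evaluation. The middle arrow is an equivalence because $X$ is a finite complex, and the resulting endomorphism of $F$ is $F\wedge\chi$, by the definition of the trace.

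It follows that the middle arrow is an equivalence over $\check B$ as well. So we get an endomorphism of $F$ in $\Loc(\check B)$ which restricts to $F\wedge\chi$. It is defined over a finite quotient of $G$. Precomposing with $\Sph\to F$ gives the factorization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let the symmetric group $\mathfrak S_r\subset\Aut(F_r)$ permute the circles of $X$. Over $B\mathfrak S_r$, the system $\Sigma^\infty X_+$ is the sum of $\Sph$ and the suspension of $\Sigma^\infty\{1,\dots,r\}_+$. Traces are additive on sums and change sign under suspension. So the restriction of $\chi$ to $B\mathfrak S_r$ is $1-\beta$, where $\beta$ is the transfer of the universal $r$-fold covering. This is the Barratt--Priddy map.

For $r\geq 2n+2$, the map $\beta$ from $B\mathfrak S_r$ to a component of $\Omega^\infty\Sph$ is an isomorphism on integral homology in degrees at most $n$, by \cite{BP} and \cite{nak}. The same is true of $\mathfrak S_r\to\Aut(F_r)$, by the theorem of Galatius \cite[Theorem 1.1]{gal2}. Hence it is true of $\chi$, and every class in $H^n(\Aut(F_r);A)$ is pulled back along $\chi$.

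By Lemma \ref{approx}(ii) and Lemma \ref{trace}, such a class is inflated from a finite quotient of $G$. Every continuous finite quotient of $G$ factors through the image of $\Aut(F_r)$ in the automorphism group of a finite characteristic $p$-quotient of $F_r$, and this completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AM} M. Artin and B. Mazur, \textit{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

\bibitem{BP} M. Barratt and S. Priddy, On the homology of non-connected monoids and their associated groups, \textit{Comment. Math. Helv.} 47 (1972).

\bibitem{BT} C.-F. B\"odigheimer and U. Tillmann, Stripping and splitting decorated mapping class groups, in \textit{Cohomological methods in homotopy theory}, Progr. Math. 196, Birkh\"auser, 2001.

\bibitem{boldsen} S. Boldsen, Improved homological stability for the mapping class group with integral or twisted coefficients, \textit{Math. Z.} 270 (2012).

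\bibitem{BC} E. H. Brown and M. Comenetz, Pontrjagin duality for generalized homology and cohomology theories, \textit{Amer. J. Math.} 98 (1976).

\bibitem{CC} R. Charney and F. R. Cohen, A stable splitting for the mapping class group, \textit{Michigan Math. J.} 35 (1988).

\bibitem{CK} R. L. Cohen and J. R. Klein, Umkehr maps, \textit{Homology Homotopy Appl.} 11 (2009).

\bibitem{cooper} J. Cooper, Two mod-$p$ Johnson filtrations, \textit{J. Topol. Anal.} 7 (2015).

\bibitem{deligne} P. Deligne, Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques, \textit{C. R. Acad. Sci. Paris S\'er. A} 287 (1978).

\bibitem{FP} L. Funar and W. Pitsch, Finite quotients of symplectic groups vs mapping class groups, \textit{North-West. Eur. J. Math.} 8 (2022).

\bibitem{gal1} S. Galatius, Mod $p$ homology of the stable mapping class group, \textit{Topology} 43 (2004).

\bibitem{gal2} S. Galatius, Stable homology of automorphism groups of free groups, \textit{Ann. of Math.} 173 (2011).

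\bibitem{harer} J. Harer, Stability of the homology of the mapping class groups of orientable surfaces, \textit{Ann. of Math.} 121 (1985).

\bibitem{HM} Y. Hoshi and S. Mochizuki, On the combinatorial anabelian geometry of nodally nondegenerate outer representations, \textit{Hiroshima Math. J.} 41 (2011).

\bibitem{KM} N. Kawazumi and S. Morita, The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes, \textit{Math. Res. Lett.} 3 (1996).

\bibitem{LS} P. Lochak and L. Schneps, Open problems in Grothendieck--Teichm\"uller theory, in \textit{Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.

\bibitem{loo} E. Looijenga, Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map, \textit{J. Algebraic Geom.} 5 (1996).

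\bibitem{SAG} J. Lurie, \textit{Spectral algebraic geometry}, manuscript, 2018.

\bibitem{MaTi} I. Madsen and U. Tillmann, The stable mapping class group and $Q(\mathbb{CP}^\infty_+)$, \textit{Invent. Math.} 145 (2001).

\bibitem{MW} I. Madsen and M. Weiss, The stable moduli space of Riemann surfaces: Mumford's conjecture, \textit{Ann. of Math.} 165 (2007).

\bibitem{MS} J. P. May and J. Sigurdsson, \textit{Parametrized homotopy theory}, Math. Surveys Monogr. 132, Amer. Math. Soc., 2006.

\bibitem{MT} S. Mochizuki and A. Tamagawa, The algebraic and anabelian geometry of configuration spaces, \textit{Hokkaido Math. J.} 37 (2008).

\bibitem{mor} S. Morita, Casson's invariant for homology 3-spheres and characteristic classes of surface bundles I, \textit{Topology} 28 (1989).

\bibitem{nak} M. Nakaoka, Decomposition theorem for homology groups of symmetric groups, \textit{Ann. of Math.} 71 (1960).

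\bibitem{RW} O. Randal-Williams, Resolutions of moduli spaces and homological stability, \textit{J. Eur. Math. Soc.} 18 (2016).

\bibitem{riba} R. Riba Garcia, \textit{Trivial 2-cocycles for invariants of mod $p$ homology spheres and Perron's conjecture}, Ph.D. thesis, Universitat Aut\`onoma de Barcelona, arXiv:2002.10589.

\bibitem{serre} J.-P. Serre, \textit{Galois cohomology}, Springer, 1997.

\bibitem{sullivan} D. Sullivan, Genetics of homotopy theory and the Adams conjecture, \textit{Ann. of Math.} 100 (1974).

\end{thebibliography}

\end{document}
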